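\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\SP}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\fm}{\mathfrak{m}}

\title{A chromatic Nullstellensatz for $\EE_n$-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

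\maketitle

{\small \tableofcontents}

\section{Introduction}

Fix a prime $p$ and a height $h\geq 1$. For a perfect $\FF_p$-algebra $\Lambda$, let $E(\Lambda)$ be the Lubin--Tate theory of the height $h$ Honda formal group over $\Lambda$, so that $\pi_0E(\Lambda)=W(\Lambda)[\![u_1,\dots,u_{h-1}]\!]$. All fields denoted $\kappa$ have characteristic $p$. Burklund, Schlank and Yuan proved:

\begin{theorem}[{\cite[Section 5]{BSY}}]\label{thm:bsy}
Every nonzero $T(h)$-local $\EE_\infty$-ring admits an $\EE_\infty$-map to $E(\kappa)$ for some algebraically closed field $\kappa$.
\end{theorem}

A system of polynomial equations over $\Z$ with a solution in $\pi_0$ of such a ring therefore has a solution in $W(\kappa)$. This explains why these rings contain no primitive $p^k$th root of unity for $p^k>2$ \cite{Dev}, and why $p$ is never nilpotent in them \cite{MNN}. Both consequences fail for $\EE_n$-rings with $n$ finite. There is a $K(1)$-local $\EE_2$-ring with $\pi_0=\Z_p[\zeta_p]$ (see \cite[Theorem 5.17]{Ang} and \cite[Example 1.3]{DL}), and for every $n$ some Moore spectrum $\SP/p^j$ is an $\EE_n$-ring \cite{Bur}.

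Devalapurkar and Levy \cite{DL} asked how much of the $\EE_\infty$ picture remains. Using ultraproducts, they excluded $\zeta_{p^k}$ from nonzero $T(h)$-local $\EE_2$-rings for $k\gg0$, and $\zeta_p$ (or $\zeta_4$ if $p=2$) from nonzero $T(h)$-local $\EE_n$-rings for $n\gg0$. Using a truncated $\delta$-operation, they excluded ramified extensions of $\Z_p$ from nonzero $K(1)$-local $\EE_4$-$\mathrm{KU}$-algebras. We show that the Nullstellensatz itself remains true, once $E(\kappa)$ is replaced by an Artinian quotient whose size is proportional to $n$.

Write $E=E(\FF_p)$ and $K=E/(p,u_1,\dots,u_{h-1})$. Say that an $E$-module has \emph{length at most $\ell$} if it has an $\ell$-step filtration whose graded pieces are finite sums of shifts of $K$. An \emph{$\HH_m$-map} between $\EE_m$-rings is a map which commutes up to homotopy with the structure maps from the free $\EE_m$-algebras. For $m\geq1$, it is in particular a map of homotopy rings which preserves all $\EE_m$-power operations.

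\begin{customthm}{A}\label{thm:main}
There is a constant $C$, depending only on $p$ and $h$, with the following property. Let $m,\ell\geq1$, and let $M$ be an $\EE_m$-$E$-algebra of length at most $\ell$. If $n\geq C\ell+m$, then every nonzero $T(h)$-local $\EE_n$-ring $R$ admits an $\HH_m$-map
\[R\longrightarrow M\otimes_EE(\kappa)\]
for some algebraically closed field $\kappa$.
\end{customthm}

\begin{example}\label{exm:targets}
There are two basic families of targets.
\begin{enumerate}
\item The quotient $E/(p^{i_0},u_1^{i_1},\dots,u_{h-1}^{i_{h-1}})$ is a tensor product of $\EE_1$-$E$-algebras, by \cite[Corollary 3.2]{Ang}. The tensor product of the evident filtrations shows that it has length at most $1+\sum_t(i_t-1)$. In particular, if $n>Cj$ then there is a ring map $\pi_0R\to W_j(\kappa)$.
\item Let $I$ be the fiber of the unit $E\to K$. The cofiber $E/I^{\ell}$ of $I^{\otimes_E\ell}\to E$ has length at most $\ell$, and for $\ell\geq 2$ it is an $\EE_{\ell-1}$-algebra by \cite[Theorem 1.5]{Bur}. Thus the precision $\ell$ and the commutativity $m$ in Theorem \ref{thm:main} can both grow linearly with $n$.
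\end{enumerate}
\end{example}

The proof of Theorem \ref{thm:bsy} depends on a detailed understanding of free $\EE_\infty$-algebras over $E$. We do not carry out the corresponding analysis for free $\EE_n$-algebras. Instead we reduce to the $\EE_\infty$ case, by showing that every sufficiently commutative $T(h)$-local ring is covered by an $\EE_\infty$-ring:

\begin{customthm}{B}\label{thm:cover}
There is a constant $c$, depending only on $p$ and $h$, with the following property. For every $m\geq1$ and every $T(h)$-local $\EE_{m+c}$-ring $R$, there is a $T(h)$-local $\EE_\infty$-ring $B$ and a map of $\EE_m$-rings $B\to R$ which is surjective on $K(h)$-homology.
\end{customthm}

The constant $c$ is the dimension of the bottom cell of a type $h$ space with a $v_h$-self map, and we may take $C=2c+2$. At height one and odd primes, $c=2$ and $C=6$ suffice.

Theorem \ref{thm:main} applies to all equations at once, with no dependence on their number or their degrees. To say what this gives, we attach two numbers to a commutative ring.

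\begin{definition}
Let $A$ be a commutative ring.
\begin{itemize}
\item Let $n_h(A)$ be the supremum of those $n\geq1$ for which there is a ring map $A\to\pi_0R$, with $R$ a nonzero $T(h)$-local $\EE_n$-ring.
\item Let $w(A)$ be the supremum of those $j\geq1$ for which there is a ring map $A\to W_j(\kappa)$, with $\kappa$ an algebraically closed field.
\end{itemize}
The supremum of the empty set is taken to be $0$.
\end{definition}

The numbers $r_{p,h,n}$ of \cite{DL} record the values of $n_h$ on cyclotomic rings. The number $w(A)$ is purely algebraic and does not involve the height. We determine $n_h$ on every commutative ring, up to constants:

\begin{customthm}{C}\label{thm:rings}
For every commutative ring $A$,
\[\tfrac23\,w(A)-2\ \leq\ n_h(A)\ \leq\ C\,\bigl(w(A)+1\bigr).\]
Moreover, $n_h(A)=\infty$ if and only if $A$ maps to $\pi_0$ of a nonzero $T(h)$-local $\EE_\infty$-ring.
\end{customthm}

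The lower bound comes from Burklund's theorem on Moore spectra. It shows that the linear rate in Theorem \ref{thm:main} cannot be improved.

\begin{example}
The ring of integers of a ramified extension of $\mathbf{Q}_p$ has $w=1$, but its orders can have arbitrarily large $w$. For instance, $A=\Z[x]/(x^2-p^{2i+1})$ has $w(A)=2i+1$, because a nonzero square in $W_j(\kappa)$ has even valuation. So at every height, the largest $n$ for which a nonzero $T(h)$-local $\EE_n$-ring can contain a square root of $p^{2i+1}$ is finite, and grows linearly with $i$.
\end{example}

\begin{remark}
The map in Theorem \ref{thm:main} can be made coherent to any finite order, at the cost of increasing $C$; Theorem \ref{thm:cellular} is the precise statement. We do not know whether it can be taken to be an $\EE_m$-map with $n$ finite. We also do not determine the best value of $C$, and our results give no information for small $n$, such as the case $n=2$ treated in \cite{DL}.
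\end{remark}

\section{Commutative covers}

This section contains the proof of Theorem \ref{thm:cover}. The ring $B$ will be the group algebra of an infinite loop space which maps to the units of $R$. We begin by fixing the constant.

\begin{definition}\label{def:c}
Let $c$ be the least positive integer for which there exist
\begin{itemize}
\item a finite connected pointed CW complex $V$ of type $h$,
\item a $K(h)$-homology isomorphism $v\colon\Sigma^dV\to V$ with $d>0$, and
\item a map $i\colon S^c\to V$ which is nonzero on reduced $K(h)$-homology.
\end{itemize}
Fix such data. Let $D$ be the Spanier--Whitehead dual of $\Sigma^{-c}\Sigma^\infty V$, and let $\epsilon\colon D\to\SP$ be the dual of $i$.
\end{definition}

Such data exist. By the periodicity theorem \cite{HS}, there is a generalized Moore spectrum $\SP/(p^{i_0},\dots,v_{h-1}^{i_{h-1}})$, and it has a $v_h$-self map. Its bottom cell is nonzero in $K(h)$-homology. By the Freudenthal suspension theorem, a high suspension of this spectrum and of these two maps is realized by spaces. For $h=1$ and $p$ odd, one can take $V=S^2\cup_pe^3$ by \cite{CN}.

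Since $K(h)_*$ is a graded field, $\epsilon$ is surjective on $K(h)$-homology. By the K\"unneth theorem, so is $\epsilon\otimes Y$ for any spectrum $Y$.

We use the Bousfield--Kuhn functor $\Phi$ from pointed spaces to $T(h)$-local spectra. It has the following properties; see \cite{Bou} and \cite[Theorem 1.1, Lemma 3.1]{Kuhn}.
\begin{enumerate}
\item[($\Phi$1)] There is a natural equivalence $\Phi\Omega^\infty\simeq L_{T(h)}$.
\item[($\Phi$2)] It preserves finite limits. Thus $\Phi\,\Map_*(U,Y)\simeq\Phi(Y)^U$, naturally in the finite pointed complex $U$.
\item[($\Phi$3)] It inverts any map which is an isomorphism on the homotopy groups at the base point in all large degrees.
\end{enumerate}

Bousfield and Kuhn construct $\Phi$ by inverting $v$ on the spaces $\Map_*(V,Y)$. When $Y$ is a delooping of the units of a $T(h)$-local ring, $v$ already acts invertibly above a fixed degree. A similar comparison between the additive and the multiplicative group underlies the logarithm of \cite{Rezk} and the study of the discrepancy spectrum in \cite{AHR}. Below, $Z\langle t\rangle$ denotes the $t$-connected cover of a pointed space $Z$, and $\GL_1R$ is pointed at $1$.

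\begin{prop}\label{prop:infloop}
Let $R$ be a $T(h)$-local $\EE_n$-ring with $n\geq1$, and put $Z=\Map_*(V,B^n\GL_1R)$. Then $Z\langle n\rangle$ is an infinite loop space.
\end{prop}

\begin{proof}
Let $V'$ be the cofiber of $v$. There is a fiber sequence
\[\Map_*(V',B^n\GL_1R)\longrightarrow Z\xrightarrow{\ v^*\ }\Omega^dZ.\]
The pointed map $\theta\colon\GL_1R\to\Omega^\infty R$ given by $x\mapsto x-1$ is an equivalence on the components of the base points. As $V'$ is connected, it follows that
\[\Omega^n\Map_*(V',B^n\GL_1R)\simeq\Map_*(V',\GL_1R)\simeq\Map_*(V',\Omega^\infty R).\]
The finite spectrum $\Sigma^\infty V'$ is $K(h)$-acyclic, hence $T(h)$-acyclic, so the last space is contractible. Therefore $v^*$ is an isomorphism on $\pi_j$ for all $j>n$. For each $t\geq n$ we obtain equivalences
\[Z\langle t\rangle\simeq(\Omega^dZ)\langle t\rangle\simeq\Omega^d\bigl(Z\langle t+d\rangle\bigr).\]
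Taking $t=n,n+d,n+2d,\dots$ gives an infinite delooping of $Z\langle n\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Put $n=m+c$ and $X=B^n\GL_1R$, and let $Z=\Map_*(V,X)$. Restriction along $i$ gives a pointed map $Z\langle n\rangle\to Z\to\Omega^cX$. Looping $m$ times, we get a map of $\EE_m$-groups
\[\gamma\colon G=\Omega^m\bigl(Z\langle n\rangle\bigr)\longrightarrow\Omega^nX\simeq\GL_1R.\]
By Proposition \ref{prop:infloop}, the $\EE_m$-structure on $G$ extends to an $\EE_\infty$-structure. Hence $B=L_{T(h)}\Sigma^\infty_+G$ is an $\EE_\infty$-ring, and $\gamma$ is adjoint to a map of $\EE_m$-rings $\beta\colon B\to R$.

To see that $\beta$ is surjective on $K(h)$-homology, consider the commutative square of pointed spaces
\[
\begin{tikzcd}[column sep=large]
G\ar[r,"\gamma"]\ar[d,"{g\mapsto[g]-1}"'] & \GL_1R\ar[d,"\theta"]\\
\Omega^\infty B\ar[r,"\Omega^\infty\beta"] & \Omega^\infty R
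\end{tikzcd}
\]
and apply $\Phi$. By ($\Phi$1), the bottom map becomes $\beta$. By ($\Phi$3), the right map becomes an equivalence $\Phi(\GL_1R)\simeq R$. By ($\Phi$2) and ($\Phi$3), the top map becomes the restriction
\[\Phi(X)^{\Sigma^mV}\longrightarrow\Phi(X)^{S^n}\simeq\Phi(\GL_1R)\simeq R\]
along $\Sigma^mi$. This restriction is the map $\epsilon\otimes R\colon D\otimes R\to R$. So $\epsilon\otimes R$ factors through $\beta$, and since it is surjective on $K(h)$-homology, so is $\beta$.
\end{proof}

\section{Maps to Artinian quotients}

We now prove Theorem \ref{thm:main}, in a stronger form which produces $\EE_m$-maps out of cellular approximations to $R$.

In this section all modules and algebras are $T(h)$-local, and tensor products are localized. An undecorated tensor product is taken over the sphere. Put $u_0=p$ and $\fm=(u_0,\dots,u_{h-1})\subset\pi_0E$. We give $K=E/u_0\otimes_E\cdots\otimes_EE/u_{h-1}$ an $\EE_1$-$E$-algebra structure as in Example \ref{exm:targets}. Its homotopy ring is the graded field $\FF_p[u^{\pm1}]$, and as a spectrum it is a sum of shifts of $K(h)$. For an $E$-module $X$ we write
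\[K_*X=\pi_*(K\otimes_EX),\]
so that $X=0$ if and only if $K_*X=0$. We also use that a ring spectrum is $T(h)$-acyclic if and only if it is $K(h)$-acyclic \cite[Lemma 2.3]{LMMT}.

Fix $m\geq 1$, and let $\PP$ be the free $\EE_m$-$E$-algebra functor.

\begin{definition}
An $\EE_m$-$E$-algebra $P$ has \emph{depth at most $s$} if there is a sequence $E=P_0\to P_1\to\cdots\to P_s=P$ in which each $P_j\to P_{j+1}$ is the pushout of $\PP(N_j)\to\PP(0)=E$ along some map $\PP(N_j)\to P_j$. No finiteness is required of the $E$-modules $N_j$.
\end{definition}

\begin{theorem}\label{thm:cellular}
Let $s,\ell\geq 1$, and let $M$ be an $\EE_m$-$E$-algebra of length at most $\ell$. Let $R$ be a nonzero $\EE_n$-$E$-algebra with
\[n\geq(c+1)s\ell+m.\]
Suppose that $P\to R$ is a map of $\EE_m$-$E$-algebras, and that $P$ has depth at most $s$. Then there is an algebraically closed field $\kappa$ and a map of $\EE_m$-$E$-algebras $P\to M\otimes_EE(\kappa)$.
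\end{theorem}

Theorem \ref{thm:main} is the case $s=2$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C=2c+2$. The $\EE_n$-$E$-algebra $R_0=E\otimes R$ is nonzero, since $K_*R_0=\pi_*(K\otimes R)\neq0$. Let $\eta\colon R_0\to\PP(R_0)$ be the inclusion of the generators, and let $\xi\colon\PP(R_0)\to R_0$ be the structure map.

The algebra $P_1=\PP(R_0)$ has depth at most $1$, with $N_0=\Sigma^{-1}R_0$. Let $P_2$ be obtained from it by attaching cells along the module map
\[\mathrm{id}-\eta\xi\colon N_1=\PP(R_0)\longrightarrow P_1.\]
Since $\xi\eta\simeq\mathrm{id}$, the map $\xi$ extends to an $\EE_m$-map $P_2\to R_0$. By Theorem \ref{thm:cellular}, there is an $\EE_m$-map $P_2\to M'=M\otimes_EE(\kappa)$.

Its restriction to $P_1$ has the form $\xi_{M'}\circ\PP(g)$ for a module map $g\colon R_0\to M'$. This restriction vanishes on $\mathrm{id}-\eta\xi$, which says that $\xi_{M'}\circ\PP(g)\simeq g\circ\xi$. So $g$ is an $\HH_m$-map of $E$-algebras, and its composite with the $\EE_m$-ring map $R\to R_0$ is an $\HH_m$-map.
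\end{proof}

The proof of Theorem \ref{thm:cellular} has two parts. We first cover $R$ by an $\EE_\infty$-ring and pass to the fiber over a Lubin--Tate point of the cover. This costs $c+1$ levels of commutativity and sends all of $K_*R$ into a field (Proposition \ref{prop:step}). We then iterate: $\ell$ such steps kill the obstruction to lifting one layer of cells of $P$ (Lemma \ref{lem:ghost}).

We need the Nullstellensatz for $\EE_\infty$-rings in the following refined form.

\begin{theorem}[{\cite[Theorem 5.1]{BSY}}]\label{thm:detect}
Let $\kappa$ be a perfect field and $B$ an $\EE_\infty$-$E(\kappa)$-algebra. There is a perfect $\kappa$-algebra $\Lambda$ of Krull dimension $0$ and a map of $\EE_\infty$-$E(\kappa)$-algebras $B\to E(\Lambda)$ which detects nilpotence. In particular, if a map of compact $B$-modules becomes null over $E(\Lambda)$, then some tensor power of it is null.
\end{theorem}

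\begin{lemma}\label{lem:point}
Let $B$ be as in Theorem \ref{thm:detect}, and let $S$ be a nonzero $\EE_1$-$B$-algebra. There is an algebraically closed field $\kappa'\supset\kappa$ and a map of $\EE_\infty$-$E(\kappa)$-algebras $B\to E(\kappa')$ with $S\otimes_BE(\kappa')\neq0$.
\end{lemma}

\begin{proof}
Choose $B\to E(\Lambda)$ as in Theorem \ref{thm:detect}, and put $S'=S\otimes_BE(\Lambda)$. Suppose that $S'=0$. Write $S$ as a filtered colimit of compact $B$-modules $S_\alpha$. Since $D$ has type $h$, the module $D\otimes B$ is compact, so the composite
\[D\otimes B\xrightarrow{\ \epsilon\otimes B\ }B\longrightarrow S\]
lifts to a map $f\colon D\otimes B\to S_\alpha$. The $E(\Lambda)$-module $D\otimes E(\Lambda)$ is also compact, so after enlarging $\alpha$ the base change of $f$ is null. Hence $f^{\otimes k}$ is null for some $k$. Composing with the multiplication of $S$, we find that
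\[D^{\otimes k}\otimes B\xrightarrow{\ \epsilon^{\otimes k}\otimes B\ }B\longrightarrow S\]
is null. The first map is surjective on $K(h)$-homology, so $1=0$ in $K(h)_*S$. This contradicts $S\neq0$.

Thus $K_*S'$ is a nonzero $\Lambda$-module. Choose a prime $\mathfrak q$ at which its localization is nonzero. Since $\Lambda$ is reduced and of dimension $0$, the ring $\Lambda_{\mathfrak q}$ is a field. Let $\kappa'$ be its algebraic closure, which is flat over $\Lambda$. The homotopy ring of $K\otimes_EE(\Lambda)$ is $\Lambda[u^{\pm1}]$, so the K\"unneth spectral sequence over this ring spectrum collapses to give
\[K_*\bigl(S\otimes_BE(\kappa')\bigr)\cong K_*S'\otimes_\Lambda\kappa'\neq0.\qedhere\]
\end{proof}

The next lemma lets us use Theorem \ref{thm:cover} in $E$-modules.

\begin{lemma}\label{lem:relative}
If a map of $E$-modules $X\to Y$ is surjective on $K(h)$-homology, then $K_*X\to K_*Y$ is surjective.
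\end{lemma}

\begin{proof}
By hypothesis, $K\otimes X\to K\otimes Y$ is surjective on homotopy groups. So it is enough to show that $K\otimes Y\to K\otimes_EY$ has a section. This map is $\mu\otimes_EY$, where $\mu\colon K\otimes E\to K$ is the action and $K\otimes E$ is an $E$-algebra through its right factor. We construct an $E$-linear section of $\mu$.

The ideal $\fm$ is the height $h$ ideal of the formal group of $E$, so its two images in $\pi_0(E\otimes E)$ generate the same ideal. Hence the right unit $E\to K\otimes E$ sends each $u_t$ to zero, and it extends $E$-linearly over $E/u_t$. The product of these extensions is a unital $E$-module map $\sigma\colon K\to K\otimes E$. The endomorphism $\mu\sigma$ of $K$ is unital and $E$-linear, so it is the identity on homotopy groups. It is therefore an equivalence.
\end{proof}

\begin{prop}\label{prop:step}
Let $k\geq1$, let $\kappa$ be a perfect field, and let $R$ be a nonzero $\EE_{k+c+1}$-$E(\kappa)$-algebra. There is an algebraically closed field $\kappa'\supset\kappa$, a nonzero $\EE_k$-$E(\kappa')$-algebra $R'$, and a map of $\EE_k$-$E(\kappa)$-algebras $R\to R'$, such that the induced map of cofibers
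\[R/E(\kappa)\longrightarrow R'/E(\kappa')\]
is zero on $K_*$.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:cover} to the underlying ring of $R$, and extend scalars to $E(\kappa)$. This gives an $\EE_\infty$-$E(\kappa)$-algebra $B$ and a map of $\EE_{k+1}$-$E(\kappa)$-algebras $B\to R$ which is surjective on $K(h)$-homology. By Lemma \ref{lem:relative}, $K_*B\to K_*R$ is surjective.

Base change from $B$-modules to left $R$-modules is $\EE_k$-monoidal \cite[Section 5.1.4]{HA}. Its right adjoint is thus lax $\EE_k$-monoidal, which makes $R$ an $\EE_k$-algebra in $B$-modules. By Lemma \ref{lem:point}, we can choose $B\to E(\kappa')$ so that the $\EE_k$-$E(\kappa')$-algebra $R'=R\otimes_BE(\kappa')$ is nonzero. We have a commutative square of $\EE_k$-$E(\kappa)$-algebras
\[
\begin{tikzcd}
B\ar[r]\ar[d] & E(\kappa')\ar[d]\\
R\ar[r] & R'.
\end{tikzcd}
\]
The left map is surjective on $K_*$, so the image of $K_*R$ in $K_*R'$ lies in that of $K_*E(\kappa')$. Hence $K_*R\to K_*(R'/E(\kappa'))$ is zero.

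Finally, $K_*E(\kappa)=\kappa[u^{\pm1}]\to K_*R$ is a map from a graded field to a nonzero ring, so it is injective. Therefore $K_*R\to K_*(R/E(\kappa))$ is surjective, and the claim follows.
\end{proof}

We also need a form of the ghost lemma; compare \cite{Chr}.

\begin{lemma}\label{lem:ghost}
Let $Q_0\to Q_1\to\cdots\to Q_\ell$ be maps of $E$-modules, each of which is zero on $K_*$. If $M$ has length at most $\ell$, then $M\otimes_EQ_0\to M\otimes_EQ_\ell$ is null as a map of $E$-modules.
\end{lemma}

\begin{proof}
Every $K$-module is free, so a map of $K$-modules which is zero on homotopy groups is null. This proves the case $\ell=1$. In general, choose a cofiber sequence $M'\to M\to M''$ in which $M'$ has length at most $\ell-1$ and $M''$ has length at most $1$. Since $M''\otimes_EQ_0\to M''\otimes_EQ_1$ is null, the map $M\otimes_EQ_0\to M\otimes_EQ_1$ lifts to $M'\otimes_EQ_1$. By induction, $M'\otimes_EQ_1\to M'\otimes_EQ_\ell$ is null.
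\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cellular}]
Put $\kappa_0=\FF_p$ and $R_0=R$. Since $n\geq(c+1)s\ell+m$, we can apply Proposition \ref{prop:step} $s\ell$ times. We obtain a commutative diagram of $\EE_m$-$E$-algebras
\[
\begin{tikzcd}
E(\kappa_0)\ar[r]\ar[d] & E(\kappa_1)\ar[r]\ar[d] & \cdots\ar[r] & E(\kappa_{s\ell})\ar[d]\\
R_0\ar[r] & R_1\ar[r] & \cdots\ar[r] & R_{s\ell}
\end{tikzcd}
\]
in which $R_t$ is a nonzero $\EE_{n-(c+1)t}$-$E(\kappa_t)$-algebra, and $\kappa_t$ is algebraically closed for $t\geq1$. Writing $Q_t=R_t/E(\kappa_t)$, each map $Q_t\to Q_{t+1}$ is zero on $K_*$.

We show by induction on $j$ that the composite $P_j\to R_0\to M\otimes_ER_{j\ell}$ lifts, as a map of $\EE_m$-$E$-algebras, to $M\otimes_EE(\kappa_{j\ell})$. This is clear for $j=0$, because $P_0=E$ is initial. A lift for some $j<s$ gives, for every $t\geq j\ell$, a commutative square of $\EE_m$-$E$-algebras
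\[
\begin{tikzcd}
P_j\ar[r]\ar[d] & M\otimes_EE(\kappa_t)\ar[d]\\
P_{j+1}\ar[r]\ar[ur,dashed] & M\otimes_ER_t,
\end{tikzcd}
\]
and these squares are compatible as $t$ varies.

The left map is a pushout of $\PP(N_j)\to\PP(0)$. So finding the dashed arrow is equivalent to solving the corresponding lifting problem in $E$-modules, with left map $N_j\to0$. That problem amounts to a map
\[o_t\colon N_j\longrightarrow\Sigma^{-1}M\otimes_EQ_t\]
to the fiber of the right map, and it has a solution exactly when $o_t$ is null. By compatibility, $o_{(j+1)\ell}$ is the composite of $o_{j\ell}$ with the map induced by $Q_{j\ell}\to Q_{(j+1)\ell}$. This is null by Lemma \ref{lem:ghost}, which completes the induction. The case $j=s$ proves the theorem, with $\kappa=\kappa_{s\ell}$.
\end{proof}

\section{Commutative rings in $\pi_0$}

It remains to prove Theorem \ref{thm:rings}. The upper bound follows from Theorem \ref{thm:main}, and for the lower bound we use the following result.

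\begin{theorem}[{\cite[Theorem 1.2]{Bur}}]\label{thm:moore}
At any prime, the Moore spectrum $\SP/p^j$ admits an $\EE_n$-algebra structure whenever $j\geq\frac32(n+1)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:rings}]
Suppose that $A$ maps to $\pi_0R$, where $R$ is a nonzero $T(h)$-local $\EE_n$-ring and $n>Cj$. The $\EE_1$-$E$-algebra $M=E/(p^j,u_1,\dots,u_{h-1})$ has length at most $j$, and $\pi_0(M\otimes_EE(\kappa))$ is the quotient ring $W_j(\kappa)$ of $\pi_0E(\kappa)$. So Theorem \ref{thm:main} gives ring maps
\[A\longrightarrow\pi_0R\longrightarrow W_j(\kappa),\]
and $w(A)\geq j$. If $w(A)$ is finite, taking $j=w(A)+1$ shows that $n_h(A)\leq C(w(A)+1)$.

The lower bound is vacuous when $w(A)\leq3$. Suppose that $A$ maps to $W_j(\kappa)$ with $j\geq4$, and put $n=\lfloor2j/3\rfloor-1\geq1$. By Theorem \ref{thm:moore}, $E(\kappa)\otimes\SP/p^j$ is an $\EE_n$-ring. It is nonzero and $T(h)$-local, and its $\pi_0$ is
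\[W_j(\kappa)[\![u_1,\dots,u_{h-1}]\!],\]
which receives a map from $A$. Hence $n_h(A)\geq n\geq\frac23j-2$.

For the last assertion, it is clear that $n_h(A)=\infty$ if $A$ maps to $\pi_0$ of a nonzero $T(h)$-local $\EE_\infty$-ring. Conversely, if $n_h(A)=\infty$, then $w(A)=\infty$ by the upper bound. Choose ring maps $f_j\colon A\to W_j(\kappa_j)$ for all $j\geq1$. Let $\kappa$ be a nonprincipal ultraproduct of the fields $\kappa_j$, which is again algebraically closed. For each $i$, the ring $W_i(\kappa)$ is the ultraproduct of the rings $W_i(\kappa_j)$. The truncations of the $f_j$ with $j\geq i$ therefore define ring maps $A\to W_i(\kappa)$, compatible as $i$ varies. Their limit is a ring map $A\to W(\kappa)\subset\pi_0E(\kappa)$.
\end{proof}

\end{document}
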